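\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The matricial simplex and Werner's problem]
{The matricial relaxation of the simplex and\\ Werner's problem on general measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 81P40, 46L07; Secondary 81P15, 90C22, 60E15}
\keywords{linear matrix inequality (LMI), Positivstellensatz, Werner state,
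local hidden state model, steering, joint measurability}

\begin{abstract}
In 1989 Werner found entangled states on $\C^d\otimes\C^d$ whose statistics under
projective measurements are explained by a local model. Two questions arise
when general measurements (POVMs) are allowed:
\begin{enumerate}[\rm (Q$_1$)]
\item do Werner's states still have a local hidden state model?
\item how much white noise makes all POVMs on $\C^d$ jointly measurable?
\end{enumerate}
Both were settled for $d=2$ by Zhang and Chitambar and by Renner.

We answer (Q$_1$) affirmatively for every $d$. The Werner state of visibility $\eta$
has a local hidden state model for all POVMs if and only if $\eta\le 1-1/d$.
We also find the exact threshold at every detection efficiency.
For (Q$_2$) we show that the critical visibility is $(1+o(1))(\log d)/d$.

The POVMs on $\C^d$ form the matricial relaxation of a simplex, and each question is
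a problem of LMI domination. Domination is equivalent to an algebraic certificate, in which
no measurement appears. We construct the certificate from a subgradient of a Gaussian average.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

This section fixes the terminology and presents the theorems.

\subsection{Measurements, pencils and hidden states}
Throughout, $d\ge2$, and $\HH_d$ is the space of Hermitian $d\times d$ complex matrices.
The probability simplex is described by the linear matrix inequality (LMI)
$\operatorname{diag}(x_1,\dots,x_n)\succeq0$, where $x_n=1-x_1-\dots-x_{n-1}$.
Substituting matrices for the variables gives its {\bf matricial relaxation}
\[
 \cP_n(d)=\Big\{M\in(\HH_d)^n \;\Big|\; M_j\succeq0,\ \sum_{j} M_j=I\Big\}.
\]
The simplex itself is $\cP_n(1)$. The points of $\cP_n(d)$ are called {\bf POVMs};
they are the measurements with $n$ outcomes on a $d$-level quantum system.
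A POVM is a {\bf basis measurement} if $M_j=e_je_j^*$ for an orthonormal basis $e_1,\dots,e_d$.

We use {\bf linear pencils} in $N$ groups of $n$ variables, with Hermitian matrix
coefficients of any size. Such a pencil is evaluated at a tuple $X$ of matrices from $\HH_d$ by
\[
 L(X)=A_0\otimes I+\sum_{k=1}^N\sum_{j=1}^n A_{k,j}\otimes X_{k,j},
\]
and $\cD_L(d)=\{X\mid L(X)\succeq0\}$. The set $\cD_L(1)$ consists of the scalar solutions.

A {\bf state} is a positive semidefinite matrix of trace one. A state $\rho$ on
$\C^d\otimes\C^d$ determines the linear map
\[
 \Lambda_\rho:\HH_d\to\HH_d,\qquad \Lambda_\rho(A)=\tr_1\big((A\otimes I)\rho\big),
\]
where $\tr_1$ is the trace over the first factor. If the first party measures $M$
and obtains $j$, the second party is left with the unnormalized state $\Lambda_\rho(M_j)$.

A {\bf local hidden state (LHS) model} for a linear map $\Lambda:\HH_d\to\HH_d$ is a probability space
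$(\Omega,\mu)$ with a measurable family of states $\sigma_\omega$ on $\C^d$, such that
for every $n$ and every $M\in\cP_n(d)$ there is a measurable {\bf response function}
$p:\Omega\to\cP_n(1)$ satisfying
\begin{equation}\label{eq:lhs}
 \Lambda(M_j)=\int p_j(\omega)\,\sigma_\omega\dd\mu(\omega),\qquad j=1,\dots,n.
\end{equation}
An LHS model for $\rho$ is one for $\Lambda_\rho$; a state without one is called {\bf steerable}.
If \eqref{eq:lhs} is required only of basis measurements, we speak of a model
{\bf for bases}. A model is {\bf uniform} if $\Omega$ is the unit sphere of $\C^d$,
with its invariant probability measure $\mathrm d\psi$, and $\sigma_\psi=\psi\psi^*$.

\subsection{Main results on Werner states}
Let $K$ be the flip $u\otimes v\mapsto v\otimes u$. The {\bf Werner state} of
visibility $\eta\in[0,1]$ is
\[
 W_\eta=\eta\,\frac{I-K}{d(d-1)}+(1-\eta)\frac{I}{d^2}.
\]
Werner \cite{We89} showed that $W_\eta$ is entangled for $\eta>1/(d+1)$ and
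nevertheless has a uniform model for projective measurements when $\eta\le1-1/d$.
Wiseman, Jones and Doherty \cite{WJD} proved that no model exists beyond this value.
Whether the model can be extended to POVMs is a question going back to \cite{We89}; see also \cite{We14}.

\begin{thm}\label{thm:werner}
Let $d\ge2$ and $0\le\eta\le1$. The state $W_\eta$ has an LHS model for all POVMs
if and only if
\[
 \eta\le 1-\frac1d .
\]
In that case the model can be taken uniform.
\end{thm}

The first model for POVMs is due to Barrett \cite{Ba}, and Nguyen and G\"uhne \cite{NG} improved it.
These two models cover the visibilities up to
\begin{equation}\label{eq:old}
 \frac{(3d-1)(d-1)^{d-1}}{(d+1)\,d^{d}}
 \qquad\text{and}\qquad
 \frac{1+(d-1)^{d+1}d^{-d}}{d+1},
\end{equation}
respectively. The second number is, to our knowledge, the best earlier bound for $d\ge3$.
It equals $43/108$ at $d=3$, where the threshold is $2/3$, and it tends to $1/e$ while the
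threshold tends to $1$. The case $d=2$ of Theorem \ref{thm:werner} is the theorem of Zhang and
Chitambar \cite{ZC} and Renner \cite{Re}. Their proofs rest on the geometry of the Bloch sphere.
The proof below treats all dimensions alike.

The method also accounts for detectors that may fail. A model {\bf with efficiency}
$\eps\in(0,1]$ is defined as before, except that $p=(p_0,\dots,p_n)$ takes values in
$\cP_{n+1}(1)$, and \eqref{eq:lhs} is replaced by
\begin{equation}\label{eq:lossy}
 \int p_0\,\sigma\dd\mu=(1-\eps)\Lambda(I),\qquad
 \int p_j\,\sigma\dd\mu=\eps\Lambda(M_j)\quad(j\ge1).
\end{equation}

\begin{thm}\label{thm:loss}
For $d\ge2$, $0\le\eta\le1$ and $0<\eps\le1$ the following are equivalent:
\begin{enumerate}[\rm (i)]
\item $W_\eta$ has a uniform LHS model with efficiency $\eps$ for all POVMs;
\item $W_\eta$ has an LHS model with efficiency $\eps$ for bases;
\item $\eps\eta\le\big(1-\frac1d\big)\big(1-(1-\eps)^{d/(d-1)}\big)$.
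\end{enumerate}
\end{thm}

Theorem \ref{thm:werner} is the case $\eps=1$. For projective measurements on a qubit,
the bound $\eta\le1-\eps/2$ appears in \cite{Ben}.

\subsection{Positivstellensatz}
Our LMI terminology follows Helton, Klep and McCullough \cite{HKM}, and Theorem \ref{thm:pos} resembles their principle:
once matrices are substituted for the variables, domination of one LMI by another is
equivalent to an algebraic certificate. For $t\in\R$ put
\[
 \Delta_t(A)=tA+(1-t)\frac{\tr A}{d}\,I ,
\]
and apply $\Delta_t$ to tuples entrywise. Since $\tr_1((A\otimes I)K)=A$,
\begin{equation}\label{eq:wernerdelta}
 \Lambda_{W_\eta}=\tfrac1d\,\Delta_{-\eta/(d-1)} .
\end{equation}
For $Z=(Z_1,\dots,Z_n)\in(\HH_d)^n$ and $A\in\HH_d$ let
\[
 F_Z(A)=\max_j\tr(Z_jA),\qquad m(Z)=\int F_Z(\psi\psi^*)\dd\psi .
\]

\begin{thm}[Positivstellensatz for hidden states]\label{thm:pos}
For $t\in\R$ the following are equivalent:
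\begin{enumerate}[\rm (i)]
\item $\frac1d\Delta_t$ has a uniform LHS model;
\item $\frac1d\Delta_t$ has an LHS model;
\item for all $n,N$ and all linear pencils $L$,
\[
 \cP_n(1)^N\subseteq\cD_L(1)\quad\Longrightarrow\quad
 \Delta_t\big(\cP_n(d)^N\big)\subseteq\cD_L(d);
\]
\item for all $n$ and $Z\in(\HH_d)^n$ there is $Y\in\HH_d$ with
\begin{equation}\label{eq:cert}
 Y\succeq\Delta_t(Z_j)\quad(j=1,\dots,n),\qquad \tr Y=d\,m(Z).
\end{equation}
\end{enumerate}
\end{thm}

We call $Y$ a {\bf certificate} for $Z$ and write $J_d$ for the set of $t$ satisfying (i)--(iv).
For $n=2$, the set $\cP_n(d)^N$ is an affine copy of the matricial cube of \cite{HKM},
and \eqref{eq:cert} is the counterpart of the condition $B\succeq\pm A$ of Ben-Tal and Nemirovski \cite{BTN}.

Theorem \ref{thm:pos} combines known ideas. The link between LMI domination, steering and
joint measurability is due to Bluhm and Nechita \cite{BN20,BN22}, and the reduction
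to uniform models to \cite{WJD}. The new ingredient is the construction of the certificate.

\begin{thm}\label{thm:cert}
Every $Z\in(\HH_d)^n$ has a certificate at $t=-1/d$. Moreover, $\min J_d=-1/d$.
\end{thm}

\subsection{Isotropic states and joint measurability}
Let $\mathbf e=\sum_k e_k\otimes e_k$, where $e_k$ is the standard basis.
For $0\le t\le1$, the {\bf isotropic state} $\rho=t\,\mathbf e\mathbf e^*/d+(1-t)I/d^2$ has
$\Lambda_\rho(A)=\frac1d\Delta_t(A^{\mathsf T})$. Transposition permutes the POVMs, so
$\rho$ has an LHS model exactly when $t\in J_d$. This also says that all noisy POVMs
$\Delta_t(M)$ are {\bf jointly measurable}: each is a classical post-processing
of the one measurement $d\,\psi\psi^*\dd\psi$. Write
\[
 H_d=\sum_{k=1}^d\frac1k,\qquad E_1(x)=\int_x^\infty \frac{e^{-y}}y\dd y,\qquad
 \lambda_d=\int_0^\infty e^{-x-dE_1(x)}\dd x .
\]

\begin{thm}\label{thm:iso}
We have $J_d=[-1/d,\,t_d]$, where
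\[
 \frac{\log d-\log(1+\log d)-1}{d}\;\le\;\lambda_d\;\le\; t_d\;\le\;\frac{H_d-1}{d-1}.
\]
In particular, $t_d=(1+o(1))(\log d)/d$ as $d\to\infty$.
\end{thm}

The upper bound is the known threshold for projective measurements \cite{APBTA,WJD}.
Almeida et al.~\cite{APBTA} bounded $t_d$ from below by the first number in \eqref{eq:old},
which is of order $1/d$. Kotowski and Oszmaniec \cite{KO} reached the projective threshold
up to a constant factor $0.02$. Theorem \ref{thm:iso} replaces this factor by $1-o(1)$.
At $d=10$, the bound of \cite{APBTA} is about $0.102$, while $\lambda_d\approx0.195$ and the
upper bound is about $0.214$. We do not determine $t_d$ exactly for $d\ge3$.

\subsection{Outline}
Section \ref{sec:prelim} contains two duality lemmas and the proof of Theorem \ref{thm:pos}.
The certificate is built in Section \ref{sec:cert} and applied to Werner states in
Section \ref{sec:werner}. Section \ref{sec:algo} computes response functions by
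convex minimization. Positive values of $t$ are the subject of Section \ref{sec:iso}.

\section{Preliminaries on the matricial simplex}\label{sec:prelim}

The map $\Delta_t$ is unital, preserves the trace, commutes with unitary conjugation,
and is self-adjoint for the trace pairing. It depends affinely on $t$.
The function $F_Z$ is convex, Lipschitz and positively homogeneous.

\subsection{Two duality lemmas}
The first lemma is the linear Positivstellensatz for $\cP_n(d)$. In quantum detection theory
it is known from \cite{YKL}.

\begin{lem}\label{lem:simplex}
Let $C_1,\dots,C_n\in\HH_d$ and $c\in\R$. Then $\sum_j\tr(C_jM_j)\le c$ for all
$M\in\cP_n(d)$ if and only if some $Y\in\HH_d$ has $\tr Y=c$ and $Y\succeq C_j$ for all $j$.
\end{lem}

\begin{proof}
Given $Y$, put $V_j=(Y-C_j)^{1/2}$. For $M\in\cP_n(d)$,
\[
 c-\sum_j\tr(C_jM_j)=\sum_j\tr(V_j^*M_jV_j)\ge0 .
\]
For the converse, let $c_0$ be the least trace of a matrix $Y$ with $Y\succeq C_j$ for all $j$.
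It is attained, by compactness. The affine space
$\{(Y-C_1,\dots,Y-C_n)\mid\tr Y=c_0\}$ contains no tuple of positive definite matrices,
since otherwise a small multiple of $I$ could be subtracted from $Y$.
Separation gives matrices $M_j\succeq0$, not all zero, with
\[
 \sum_j\tr\big((Y-C_j)M_j\big)\le0\qquad\text{whenever }\tr Y=c_0 .
\]
Hence $\sum_jM_j$ is orthogonal to the traceless matrices, and after scaling it equals $I$.
Thus $c_0\le\sum_j\tr(C_jM_j)\le c$. Add $\frac{c-c_0}dI$ to a minimizer.
\end{proof}

The second lemma is the usual separation criterion for a fixed family of hidden states;
compare \cite{NMVJ}.

\begin{lem}\label{lem:response}
Let $R_1,\dots,R_n\in\HH_d$. There is a measurable map $p$ from the unit sphere to $\cP_n(1)$ with
$R_j=\int p_j(\psi)\psi\psi^*\dd\psi$ for all $j$ if and only if
\[
 \sum_j\tr(Z_jR_j)\le m(Z)\qquad\text{for all }Z\in(\HH_d)^n .
\]
\end{lem}

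\begin{proof}
The maps $p$ form a closed bounded convex subset of $L^2(\mathrm d\psi;\R^n)$, which is
weakly compact. The tuples $R$ they produce therefore form a compact convex set.
Its support function at $Z$ is
\[
 \sup_p\int\sum_jp_j(\psi)\,\psi^*Z_j\psi\dd\psi=\int\max_j\psi^*Z_j\psi\dd\psi=m(Z).\qedhere
\]
\end{proof}

\subsection{Hidden states and domination}
By the two lemmas, each of (i) and (iv) in Theorem \ref{thm:pos} is equivalent to
\begin{equation}\label{eq:dual}
 \sum_j\tr\big(Z_j\Delta_t(M_j)\big)\le d\,m(Z)
 \qquad\text{for all $n$, $Z\in(\HH_d)^n$, $M\in\cP_n(d)$.}
\end{equation}

\begin{proof}[Proof of Theorem {\rm\ref{thm:pos}}]
As (i) trivially implies (ii), it is enough to show that (ii) implies (iii) and that (iii) implies \eqref{eq:dual}.

Assume (ii), and let $X\in\cP_n(d)^N$. Choose a response function for each of the $N$ POVMs
in $X$. Together they form a map $p:\Omega\to\cP_n(1)^N$. Summing \eqref{eq:lhs} over $j$
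gives $d\int\sigma\dd\mu=I$, so
\[
 L(\Delta_t(X))=d\int L(p(\omega))\otimes\sigma_\omega\dd\mu(\omega).
\]
This is positive semidefinite if $\cP_n(1)^N\subseteq\cD_L(1)$.

Assume (iii), and fix $Z$, $M$ and $\delta>0$. For independent Haar unitaries $U_k$, the averages
$\frac1N\sum_{k\le N}\max_j\psi^*U_kZ_jU_k^*\psi$ converge almost surely to $m(Z)$ on a
countable dense set of unit vectors $\psi$. They are equicontinuous, so the convergence is uniform.
Fix $U_1,\dots,U_N$ for which the average is at most $m(Z)+\delta$ everywhere. Then
\[
 L(x)=(m(Z)+\delta)I-\frac1N\sum_{k,j}(U_kZ_jU_k^*)^{\mathsf T}x_{k,j}
\]
is positive semidefinite on $\cP_n(1)^N$. Put $X_{k,j}=U_kM_jU_k^*$. From
$\mathbf e^*(A^{\mathsf T}\otimes B)\mathbf e=\tr(AB)$ we get
\[
 0\le\mathbf e^*L(\Delta_t(X))\mathbf e
 =d\,(m(Z)+\delta)-\sum_j\tr\big(Z_j\Delta_t(M_j)\big).
\]
Letting $\delta\to0$ proves \eqref{eq:dual}.
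\end{proof}

The inequalities \eqref{eq:dual} are affine in $t$, so $J_d$ is a closed interval.
It contains $0$, as the constant response functions $p_j=\tr(M_j)/d$ show.

From now on $\xi$ is a {\bf standard complex Gaussian vector} in $\C^d$, normalized by $\E\,\xi\xi^*=I$.
In any orthonormal basis its coordinates are independent. Each has a uniform argument,
independent of its modulus, and its squared modulus is exponential with mean $1$.
The direction $\xi/\|\xi\|$ is uniform and independent of $\|\xi\|^2$,
which has the gamma distribution with shape $d$. By homogeneity,
\begin{equation}\label{eq:gauss}
 \E F_Z(\xi\xi^*)=d\,m(Z).
\end{equation}

\begin{example}\label{ex:basis}
Take $M_j=e_je_j^*$ and $Z_j=\mp e_je_j^*$. The minimum of $d$ independent exponential
variables of mean $1$ has mean $1/d$, and their maximum has mean $H_d$.
So \eqref{eq:dual} and \eqref{eq:gauss} give $1/d\le1+(d-1)t\le H_d$, that is,
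\begin{equation}\label{eq:necessary}
 J_d\subseteq\Big[-\frac1d,\ \frac{H_d-1}{d-1}\Big].
\end{equation}
These are the bounds of \cite{WJD}. We return to the left endpoint in Example \ref{ex:basis2}.
\end{example}

\section{Construction of the certificate}\label{sec:cert}

A matrix inequality $Y\succeq\Delta_t(Z_j)$ can be checked on one unit vector $\varphi$ at a time.
This is the advantage of the certificate: a POVM involves many nonorthogonal directions,
whereas here we have to understand only one coordinate of $\xi$.

\subsection{An inequality in one direction}
Fix a unit vector $\varphi\in\C^d$ and write
\[
 P=\varphi\varphi^*,\qquad z=\varphi^*\xi,\qquad h=\xi-z\varphi .
\]
Then $h$ is a standard complex Gaussian vector in $\varphi^\perp$, independent of $z$.
The notation $\E[\,\cdot\,;A]$ means expectation restricted to the event $A$.

\begin{lem}\label{lem:key}
If $f:\HH_d\to\R$ is convex and Lipschitz, then for all $s>0$,
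\[
 \E\big[f(\xi\xi^*);\ |z|^2>s\big]\ \ge\ e^{-s}\,\E f(\xi\xi^*+sP).
\]
\end{lem}

\begin{proof}
Let $\zeta=z/|z|$ and $y=i\sqrt s\,\zeta\varphi$. Then $\xi\pm y=z_\pm\varphi+h$, where
\[
 z_\pm=\zeta\,\big(|z|\pm i\sqrt s\big),\qquad |z_\pm|^2=|z|^2+s .
\]
Given $|z|$, the argument of $z_\pm$ is uniform. Because the exponential distribution has no memory,
each of $z_+$ and $z_-$ has the law of $z$ conditioned on $|z|^2>s$. Both are independent of $h$.
Hence each of $\xi+y$ and $\xi-y$ has the law of $\xi$ conditioned on this event, whose probability is $e^{-s}$.
Finally,
\[
 \tfrac12(\xi+y)(\xi+y)^*+\tfrac12(\xi-y)(\xi-y)^*=\xi\xi^*+yy^*=\xi\xi^*+sP .
\]
Apply $f$, use convexity, and take expectations.
\end{proof}

A step at a right angle, which increases the squared length by the same amount for either sign,
is a familiar device in balancing games \cite{Sp}.

\subsection{The certificate as a subgradient}
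Fix $Z\in(\HH_d)^n$. Let $\tau$ be exponential with mean $1/d$ and independent of $\xi$. The function
\[
 Q(B)=\E F_Z(\xi\xi^*+\tau I+B),\qquad B\in\HH_d,
\]
is finite and convex. Choose a subgradient $G\in\HH_d$ of $Q$ at $0$, so that
\begin{equation}\label{eq:subgrad}
 Q(B)\ge Q(0)+\tr(GB)\qquad\text{for all }B\in\HH_d,
\end{equation}
and define
\begin{equation}\label{eq:Y}
 Y=\frac1d\big(Q(0)I-G\big).
\end{equation}
Let $\beta$ be a random variable in $[0,1]$ with
\begin{equation}\label{eq:beta}
 \PP(\beta\le x)=x^{d-1},\qquad\text{so that}\qquad \E\beta=1-\frac1d .
\end{equation}

\begin{prop}\label{prop:Y}
The matrix \eqref{eq:Y} has the following properties:
\begin{enumerate}[\rm (1)]
\item $\tr Y=d\,m(Z)$;
\item $\varphi^*Y\varphi\ge\E F_Z\big(\Delta_{-\beta/(d-1)}(\varphi\varphi^*)\big)$ for every unit vector $\varphi$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The function $u(r)=\E F_Z(\xi\xi^*+rI)$ is Lipschitz on $\R$, and for $s\in\R$,
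\[
 Q(sI)=d\,e^{ds}\int_s^\infty e^{-dr}u(r)\dd r .
\]
Thus $s\mapsto Q(sI)$ is differentiable, with derivative $d\,(Q(0)-u(0))$ at $s=0$.
By \eqref{eq:subgrad}, it has a supporting line of slope $\tr G$ there. So
$\tr G=d\,(Q(0)-u(0))$, and
\[
 \tr Y=Q(0)-\tfrac1d\tr G=u(0)=d\,m(Z)
\]
by \eqref{eq:gauss}.

(2) Condition on $\tau$ and apply Lemma \ref{lem:key} to $f(A)=F_Z(A+\tau I)$. This yields
\[
 Q(0)\ \ge\ e^{-s}Q(sP)+\E\big[F_Z(\xi\xi^*+\tau I);\ |z|^2\le s\big].
\]
By \eqref{eq:subgrad}, $Q(sP)\ge Q(0)+s\,\varphi^*G\varphi$. Substitute this and divide by
$1-e^{-s}=\PP(|z|^2\le s)$ to obtain
\[
 Q(0)-\frac{se^{-s}}{1-e^{-s}}\,\varphi^*G\varphi\ \ge\
 \E\big[F_Z(\xi\xi^*+\tau I)\ \big|\ |z|^2\le s\big].
\]
On the event $|z|^2\le s$, which is independent of $(h,\tau)$, we have
$\|\xi\xi^*-hh^*\|\le s+2\sqrt s\,\|h\|$. As $F_Z$ is Lipschitz, letting $s\to0$ gives
\begin{equation}\label{eq:limit}
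 d\,\varphi^*Y\varphi=Q(0)-\varphi^*G\varphi\ \ge\ \E F_Z(hh^*+\tau I).
\end{equation}

Given $\tau$ and $\|h\|$, the mean of $hh^*$ is $\|h\|^2(I-P)/(d-1)$.
The variables $\|h\|^2$ and $d\cdot\tau$ are independent and gamma distributed with shapes $d-1$ and $1$.
Their sum $S$ therefore has mean $d$ and is independent of $\|h\|^2/S$, which has the law \eqref{eq:beta}.
With $\beta=\|h\|^2/S$,
\[
 \|h\|^2\,\frac{I-P}{d-1}+\tau I
 =S\Big(\beta\,\frac{I-P}{d-1}+(1-\beta)\frac Id\Big)
 =S\,\Delta_{-\beta/(d-1)}(P).
\]
By Jensen's inequality and homogeneity, the right side of \eqref{eq:limit} is at least
$d\,\E F_Z(\Delta_{-\beta/(d-1)}(P))$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:cert}}]
Since $\E\beta/(d-1)=1/d$, Proposition \ref{prop:Y}(2) gives, for each $j$ and each unit vector $\varphi$,
\[
 \varphi^*Y\varphi\ \ge\ \E\tr\big(Z_j\Delta_{-\beta/(d-1)}(P)\big)
 =\tr\big(Z_j\Delta_{-1/d}(P)\big)=\varphi^*\Delta_{-1/d}(Z_j)\varphi .
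\]
The matrix $Y$ does not depend on $\varphi$, so $Y\succeq\Delta_{-1/d}(Z_j)$.
By Proposition \ref{prop:Y}(1), $Y$ is a certificate. Hence $-1/d\in J_d$, and by
\eqref{eq:necessary} no smaller number lies in $J_d$.
\end{proof}

\begin{example}[Example \ref{ex:basis} revisited]\label{ex:basis2}
For $Z_j=-e_je_j^*$ we have $d\,m(Z)=-1/d$ and
\[
 \Delta_{-1/d}(Z_j)=-\frac1{d^2}I-\frac1d(I-e_je_j^*),
\]
so $Y=-I/d^2$ is a certificate. Werner's response function for this basis selects the index $j$
for which $|e_j^*\xi|^2$ is least. That minimum has the law of $\tau$, and the other squared moduli
exceed it by independent exponential variables. Given the outcome $j$, the diagonal of $\xi\xi^*$
is thus distributed as the diagonal of $hh^*+\tau I$ with $\varphi=e_j$.
This explains the choice of $\tau$ in the definition of $Q$.
\end{example}

\section{Werner states: Steering and locality}\label{sec:werner}

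\subsection{The thresholds}

\begin{proof}[Proof of Theorem {\rm\ref{thm:werner}}]
By \eqref{eq:wernerdelta} and Theorem \ref{thm:pos}, $W_\eta$ has an LHS model if and only if it has a
uniform one, if and only if $-\eta/(d-1)\in J_d$. The interval $J_d$ contains $0$ and has
left endpoint $-1/d$ by Theorem \ref{thm:cert}.
\end{proof}

To handle losses we use the whole law of $\beta$: the detector fires when $\beta$ is large.

\begin{proof}[Proof of Theorem {\rm\ref{thm:loss}}]
Let $x=(1-\eps)^{1/(d-1)}$, so that $\PP(\beta>x)=\eps$. Define $\eta_*\in[0,1]$ by
\[
 \eps\eta_*=\E[\beta;\ \beta>x]=\Big(1-\frac1d\Big)(1-x^d).
\]
Condition (iii) says $\eta\le\eta_*$. Clearly (i) implies (ii).

(iii) $\Rightarrow$ (i). At $\eta=0$ the constants $p_0=1-\eps$ and $p_j=\eps\tr(M_j)/d$
satisfy \eqref{eq:lossy}. These equations are affine in $(p,\eta)$, so it suffices to treat $\eta=\eta_*$.
Put $t=-\eta_*/(d-1)$. Let $Z=(Z_0,\dots,Z_n)$, and let $Y$ be the matrix \eqref{eq:Y} for this tuple.
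Set
\[
 C=\E\big[\Delta_{-\beta/(d-1)}(Z_0);\ \beta\le x\big],\qquad\text{so that}\qquad \tr C=(1-\eps)\tr Z_0 .
\]
Fix $j\ge1$. In Proposition \ref{prop:Y}(2), bound $F_Z$ from below by its $j$th term when $\beta>x$,
and by its $0$th term otherwise. The result is $Y\succeq\eps\Delta_t(Z_j)+C$.
Pairing with $M\in\cP_n(d)$ and summing over $j$ gives
\[
 d\,m(Z)=\tr Y\ \ge\ \eps\sum_{j=1}^n\tr\big(Z_j\Delta_t(M_j)\big)+(1-\eps)\tr Z_0 .
\]
Now apply Lemma \ref{lem:response} to $R_0=(1-\eps)I/d$ and $R_j=\eps\Delta_t(M_j)/d$.

(ii) $\Rightarrow$ (iii). This is the averaging argument of \cite{WJD}.
Let $e_1,\dots,e_d$ be any orthonormal basis, and put $R_j=\eps\Lambda_{W_\eta}(e_je_j^*)$.
Then $\tr R_j=\eps/d$ and $e_j^*R_je_j=\eps(1-\eta)/d^2$. By \eqref{eq:lossy},
\[
 \eps(\eta-x)=\sum_j\big((1-x)\tr R_j-d\,e_j^*R_je_j\big)
 \le\int\Big(1-x-d\min_je_j^*\sigma_\omega e_j\Big)_+\dd\mu(\omega).
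\]
Average over Haar distributed bases. The averaged integrand is a convex, unitarily invariant function
of the state $\sigma_\omega$, so it is at most its value at a state of rank one.
For such a state, $(e_j^*\sigma_\omega e_j)_j$ is uniformly distributed on $\cP_d(1)$.
The points of $\cP_d(1)$ with all coordinates at least $(1-a)/d$ form a copy of $\cP_d(1)$ scaled by $a\in[0,1]$.
Hence $1-d\min_je_j^*\sigma_\omega e_j$ has the law \eqref{eq:beta}, and
\[
 \eps(\eta-x)\le\E(\beta-x)_+=\eps(\eta_*-x).\qedhere
\]
\end{proof}

\subsection{Bell locality}
Werner's question was posed for hidden variables, with both parties measuring. It is answered as well.

\begin{cor}\label{cor:bell}
Let $0\le\eta\le1-1/d$. For all POVMs $M$ and $M'$ on $\C^d$,
\[
 \tr\big((M_j\otimes M'_k)W_\eta\big)=\int p_j(\psi)\,q_k(\psi)\dd\psi ,
\]
where the response function $p$ depends only on $M$, and the response function $q$ only on $M'$.
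\end{cor}

\begin{proof}
Take $p$ from Theorem \ref{thm:werner} and $q_k(\psi)=\psi^*M'_k\psi$.
\end{proof}

Popescu \cite{Po} showed that for $d\ge5$ the state $W_{1-1/d}$ violates the CHSH inequality
after both parties project onto a two-dimensional subspace. By Corollary \ref{cor:bell}, no single round
of POVMs on one copy reveals this nonlocality. States with both properties were first obtained in
\cite{HQBB}, by another construction. We now see that Popescu's original examples have them.

\section{Computing the response functions}\label{sec:algo}

Lemma \ref{lem:response} produces response functions by separation. Strictly inside the threshold
they can be found by a smooth convex minimization in $(n-1)d^2$ real variables.

\begin{center}
{\bf The response algorithm}
\end{center}

\noindent Given: $M\in\cP_n(d)$ with all $M_j\neq0$, and $t$ with $-1/d<t\le0$.

\smallskip\noindent
Minimize
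\[
 \Phi(Z)=\int\log\sum_je^{\psi^*Z_j\psi}\dd\psi-\frac1d\sum_j\tr\big(Z_j\Delta_t(M_j)\big)
\]
over the subspace $\mathcal Z=\{Z\in(\HH_d)^n\mid\sum_j\tr(M_j)Z_j=0\}$.

\smallskip\noindent
Conclude: a minimizer $Z$ exists, and
$p_j(\psi)=e^{\psi^*Z_j\psi}\big/\sum_ke^{\psi^*Z_k\psi}$ is a response function for $M$
in the uniform model of $\frac1d\Delta_t$.

\begin{proof}[Justification]
Write $\Delta_t=\theta\Delta_{-1/d}+(1-\theta)\Delta_0$ with $0\le\theta<1$.
On $\mathcal Z$ we have $\sum_j\tr(Z_j\Delta_0(M_j))=0$, so \eqref{eq:dual} at $-1/d$ gives
$\Phi(Z)\ge(1-\theta)m(Z)$. For $Z\in\mathcal Z$, a combination of the numbers $\psi^*Z_j\psi$
with positive weights vanishes. Their maximum is therefore nonnegative, and is zero only if they all vanish.
Thus $m>0$ on $\mathcal Z\smallsetminus\{0\}$. By homogeneity of $m$, the function $\Phi$ is coercive on
$\mathcal Z$ and has a minimizer there.

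Adding the same matrix to every $Z_j$ does not change $\Phi$. So this point minimizes $\Phi$
on all of $(\HH_d)^n$, and the gradient vanishes. The gradient with respect to $Z_j$ is
$\int p_j(\psi)\psi\psi^*\dd\psi-\frac1d\Delta_t(M_j)$.
\end{proof}

\section{More on white noise: Isotropic states}\label{sec:iso}

In Section \ref{sec:cert} we differentiated Lemma \ref{lem:key} at $s=0$. Here we integrate it over $s$
and iterate the resulting inequality.

\subsection{A stick-breaking inequality}
Let $b,b_1,b_2,\dots$ be independent with density $d(1-x)^{d-1}$ on $[0,1]$, and let $\psi$ be a
uniform unit vector independent of them.

\begin{lem}\label{lem:step}
Let $P$ be a random rank one projection, independent of $(b,\psi)$, with $\E P=I/d$. Then for every $Z$,
\[
 \E F_Z\big(bP+(1-b)\psi\psi^*\big)\le m(Z).
\]
\end{lem}

\begin{proof}
First fix $P=\varphi\varphi^*$. Integrating Lemma \ref{lem:key} over $s>0$ gives
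\[
 \E\big[|z|^2F_Z(\xi\xi^*)\big]\ge\E F_Z(\xi\xi^*+\kappa P),
\]
where $\kappa$ is exponential with mean $1$ and independent of $\xi$.
Since $\E\|\xi\|^4=d(d+1)$, the left side equals $(d+1)\tr(Y_0P)$, where
\[
 Y_0=d\int F_Z(\psi\psi^*)\,\psi\psi^*\dd\psi,\qquad \tr Y_0=d\,m(Z).
\]
The sum $\kappa+\|\xi\|^2$, the ratio $\kappa/(\kappa+\|\xi\|^2)$ and the direction of $\xi$ are independent.
The sum has mean $d+1$ and the ratio has the law of $b$. So the right side equals
$(d+1)\,\E F_Z(bP+(1-b)\psi\psi^*)$. Divide by $d+1$ and average over $P$.
\end{proof}

Define the {\bf stick-breaking weights}, as in Sethuraman's construction of the Dirichlet process \cite{Se}, by
\[
 r_0=1,\qquad r_k=(1-b_1)\cdots(1-b_k),\qquad \pi_k=r_{k-1}b_k .
\]
Since $\E r_k=(d/(d+1))^k\to0$, we have $\sum_k\pi_k=1$ almost surely.

\begin{prop}\label{prop:dirichlet}
Let $P_1,P_2,\dots$ be independent random rank one projections with mean $I/d$, independent of $(b_k)$.
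Then $\E F_Z\big(\sum_k\pi_kP_k\big)\le m(Z)$ for every $Z$.
\end{prop}

\begin{proof}
Take $\psi$ independent of all other variables. Let $B_\ell=\sum_{k\le\ell}\pi_kP_k$ and
$X_\ell=B_\ell+r_\ell\psi\psi^*$. Then
\[
 X_{\ell+1}=B_\ell+r_\ell\big(b_{\ell+1}P_{\ell+1}+(1-b_{\ell+1})\psi\psi^*\big).
\]
Condition on $(b_k,P_k)_{k\le\ell}$. For $A$ of trace one,
$F_Z(B_\ell+r_\ell A)=F_{Z'}(A)$, where $Z'_j=r_\ell Z_j+\tr(Z_jB_\ell)I$.
Lemma \ref{lem:step} for $Z'$ now shows that $\E F_Z(X_{\ell+1})\le\E F_Z(X_\ell)$.
As $\E F_Z(X_0)=m(Z)$ and $X_\ell\to\sum_k\pi_kP_k$ almost surely, bounded convergence finishes the proof.
\end{proof}

\subsection{Selecting the largest weight}
We need the following classical facts \cite[Chapter 9]{Ki}. Let $\gamma_1>\gamma_2>\cdots$ be the points
of a Poisson process on $(0,\infty)$ with intensity $d\,x^{-1}e^{-x}$. Their sum $\Gamma$ is gamma
distributed with shape $d$ and is independent of $(\gamma_k/\Gamma)_k$. The latter sequence
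has the same law as the decreasing rearrangement of $(\pi_k)$.

Since $\PP(\gamma_1\le x)=e^{-dE_1(x)}$, it follows that
\begin{equation}\label{eq:lambda}
 d\,\E\max_k\pi_k=\E\gamma_1=\int_0^\infty x\cdot\frac{d\,e^{-x}}x\,e^{-dE_1(x)}\dd x=d\,\lambda_d .
\end{equation}

\begin{proof}[Proof of Theorem {\rm\ref{thm:iso}}]
By Theorem \ref{thm:cert} and \eqref{eq:necessary}, $J_d=[-1/d,t_d]$ with $t_d\le(H_d-1)/(d-1)$.

We verify \eqref{eq:dual} for $t=\lambda_d$. Given $M\in\cP_n(d)$, take spectral decompositions
$M_j=\sum_a w_{j,a}P_{j,a}$ with rank one projections $P_{j,a}$. The weights $w_{j,a}\ge0$ add up to $d$.
Let $(\iota_k,P_k)$, $k\ge1$, be independent pairs, independent of $(b_k)$, each equal to $(j,P_{j,a})$
with probability $w_{j,a}/d$. Then
\[
 \E[P_k;\ \iota_k=j]=\frac{M_j}d,\qquad \PP(\iota_k=j)=\frac{\tr M_j}d,\qquad \E P_k=\frac Id .
\]
Put $X=\sum_k\pi_kP_k$, and let $\nu$ be the first index at which $\pi_k$ is largest.
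Given $(b_k)$, the index $\nu$ is fixed and the other pairs are independent of $(\iota_\nu,P_\nu)$.
Hence, by \eqref{eq:lambda},
\[
 \E[X;\ \iota_\nu=j]=\lambda_d\,\frac{M_j}d+(1-\lambda_d)\frac{\tr M_j}d\cdot\frac Id
 =\frac1d\Delta_{\lambda_d}(M_j).
\]
Proposition \ref{prop:dirichlet} gives
\[
 m(Z)\ge\E F_Z(X)\ge\E\tr(Z_{\iota_\nu}X)=\frac1d\sum_j\tr\big(Z_j\Delta_{\lambda_d}(M_j)\big),
\]
so $\lambda_d\in J_d$.

It remains to estimate $\lambda_d$. By Jensen's inequality,
$E_1(x)=e^{-x}\int_0^\infty\frac{e^{-y}}{x+y}\dd y\ge\frac{e^{-x}}{1+x}$.
Let $c=d/(1+\log d)$, so that $1\le c\le d$. For $0<x\le\log c$ we have $dE_1(x)\ge ce^{-x}$. Therefore
\begin{align*}
 d\,\lambda_d=\int_0^\infty\PP(\gamma_1>x)\dd x
 &\ge\int_0^{\log c}\big(1-\exp(-ce^{-x})\big)\dd x\\
 &=\log c-\int_1^c\frac{e^{-y}}y\dd y\ \ge\ \log c-1 .
\end{align*}
The asymptotic formula follows because $H_d=\log d+O(1)$.
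\end{proof}

When $d=2$, the map $\Delta_{-1}$ permutes the POVMs and $\Delta_t\Delta_{-1}=\Delta_{-t}$.
So Theorem \ref{thm:cert} gives $J_2=[-\frac12,\frac12]$, in agreement with \cite{ZC,Re}.
This symmetry is absent for $d\ge3$, and we leave open whether $t_d=(H_d-1)/(d-1)$ there.

\end{document}
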